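\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Av}{\mathrm M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\df}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\NNef}{NNef}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\mld}{mld}

\title[Rational curves on log canonical K\"ahler pairs]{Disc functionals and the length of rational curves on log canonical K\"ahler pairs}
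\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q15; 32U35; 14E30}
\keywords{Disc functionals, rational curves, minimal log discrepancies}

\begin{document}

\begin{abstract}
We prove the Miyaoka--Mori theorem on a compact K\"ahler pair for every non-nef subvariety which is not contained in the non-lc locus. For log canonical pairs we lower the constant $n+1$ to $\dim F+1-a$, where $F$ is swept out by chains of rational curves of low degree and $a$ is the minimal log discrepancy along the non-nef locus. The hypothesis and the constant are both optimal. As an application, we extend the Ionescu--Wi\'sniewski inequality to log canonical K\"ahler pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to find the right hypothesis and the right constant in the Miyaoka--Mori theorem for singular compact K\"ahler spaces. On a projective $n$-fold, bend-and-break produces rational curves of bounded degree through the points of a $K_X$-negative curve in the smooth locus \cite{MM86}. The optimal uniform constant is $n+1$, by Jovinelly, Lehmann and Riedl \cite{JLR}. A logarithmic bend-and-break theorem for projective snc pairs is due to Chen and Tseng \cite{ChT}.

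In the K\"ahler setting, Ou \cite{Ou} characterized uniruled manifolds. Li, Sun, Wang and Zhou \cite{LSWZ} then obtained the constant $n+1$ by a variational argument with holomorphic discs, related to \cite{DGX,OAI}. Their Miyaoka--Mori theorem excludes subvarieties of $X_{\rm sing}\cup\Supp B$, and its constant depends only on $n$. We develop their method to remove both limitations. The minimal model program is not used.

\subsection{A criterion for rational curves on compact K\"ahler pairs}

A \emph{pair} $(X,B)$ consists of a connected normal space $X$ and an $\mathbb R$-divisor $B\ge0$ such that $K_X+B$ is $\mathbb R$-Cartier. For an analytic set $N\subsetneq X$, let $\mld(N)$ be the infimum of the log discrepancies of the prime divisors over $X$ with center contained in $N$. We put $\mld(X):=0$.

For a pseudoeffective class $\gamma$ and a prime divisor $G$ on a resolution $\pi$, let $\nu(\gamma,G)$ be the minimal multiplicity of $\pi^*\gamma$ along $G$ \cite{Bou04}. The \emph{non-nef locus} $\NNef(\gamma)$ is the union of the centers of all $G$ with $\nu(\gamma,G)>0$. If $\gamma$ is not pseudoeffective, we put $\NNef(\gamma):=X$.

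\begin{theorem}\label{thm:main}
Let $(X,B)$ be a compact K\"ahler pair of dimension $n$, let $\omega$ be a K\"ahler form and let $t>0$. Let $x\in\NNef(K_X+B+t\omega)$ be a point at which $(X,B)$ is log canonical. Let $F\ni x$ be an analytic set containing every point joined to $x$ by a chain of rational curves $\Gamma$ with $t\,\omega\cdot\Gamma\le n+1$ (for instance, $F=X$).
\begin{enumerate}
\item There is a rational curve $R$ through $x$ with
\[
t\,\omega\cdot R\le\dim_xF+1 .
\]
\item Assume that $(X,B)$ is log canonical, and let $N\subsetneq X$ be an analytic set containing $\NNef(K_X+B+t\omega)$. Then there is a rational curve $R$ through $x$ with
\[
t\,\omega\cdot R\le\dim_x(F\cap N)+1-\mld(N).
\]
\end{enumerate}
\end{theorem}

For projective varieties, uniruledness of such loci is due to Takayama \cite{Tak08} and Boucksom--Broustet--Pacienza \cite{BBP}.

On a manifold, the criterion \cite[Theorem~1.1]{LSWZ} gives $t\,\omega\cdot R\le n+1$ at each point where a certain disc functional is unbounded (their $\delta$ is our $2\pi t$). Theorem~\ref{thm:main} sharpens it as follows.

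\begin{corollary}\label{cor:smooth}
Let $(X,\omega)$ be a compact K\"ahler manifold and $t>0$. Let $N$ be the non-K\"ahler locus of $K_X+t\omega$, with $N=X$ if this class is not big. Then $N$ contains every point to which \cite[Theorem~1.1]{LSWZ} applies, and every point of $N$ lies on a rational curve $R$ with
\[
t\,\omega\cdot R\le 2\dim N+1-n .
\]
\end{corollary}

\subsection{Rational curves through non-nef subvarieties}

The next result is proved in \cite[Theorem~1.5]{LSWZ} with $c=n+1$, for $Y\not\subset X_{\rm sing}\cup\Supp B$.

\begin{theorem}\label{thm:MM}
Let $(X,B)$ be a compact K\"ahler pair of dimension $n$. Let $Y\subset X$ be an irreducible subvariety of dimension $d\ge1$ which is not contained in the non-lc locus. Let $\omega_1,\dots,\omega_{d-1}$ be nef classes, put
\[
L_Y(\gamma):=\int_Y\gamma\wedge\omega_1\wedge\dots\wedge\omega_{d-1},
\]
and assume $L_Y(K_X+B)<0$. For every nef class $\alpha$ and every $x\in Y$ there is a rational curve $R$ through $x$ with
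\[
\alpha\cdot R\le c\,\frac{L_Y(\alpha)}{-L_Y(K_X+B)},\qquad c=n+1 .
\]
If $(X,B)$ is log canonical, one may take $c=\dim_xN+1-\mld(N)$ for any analytic set $N\supset\NNef(K_X+B)$. If it is log canonical and $K_X+B$ is pseudoeffective, one may take $c=n$.
\end{theorem}

\subsection{Lengths and minimal log discrepancies}

For a nef class $\alpha$, let $\Null(\alpha)$ be the union of the positive-dimensional irreducible subvarieties $Y$ with $\int_Y\alpha^{\dim Y}=0$.

\begin{corollary}\label{cor:length}
Let $(X,B)$ be a log canonical compact K\"ahler pair and let $\omega$ be a K\"ahler form such that $\alpha:=K_X+B+\omega$ is nef. Let $x\in N:=\Null(\alpha)$, and let $F$ be an analytic set containing all chains of $\alpha$-trivial rational curves through $x$, and $x$ itself. Then there is a rational curve $R$ through $x$ with $\alpha\cdot R=0$ and
\begin{equation}\label{eq:IW}
0<-(K_X+B)\cdot R\le\dim_xF+1-\mld(N).
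\end{equation}
In particular, \eqref{eq:IW} holds for a contraction onto a compact K\"ahler space for which $-(K_X+B)$ is relatively ample, with $N$ the union of the positive-dimensional fibres and $F$ the fibre through $x$.
\end{corollary}

If $X$ is smooth and $B=0$, then $\mld(N)=n-\dim N$, and \eqref{eq:IW} is the inequality of Ionescu and Wi\'sniewski \cite{Ion86,Wis91}. For singular projective pairs, Kawamata \cite{Kaw91} bounded the length by twice the dimension of the exceptional locus, and \cite{JLR} gives $n+1$. For generalized klt K\"ahler pairs, the cone theorems of \cite{HP24,HLX} have the bound $2n$. The bound $n+1$ of \cite[Corollary~1.6]{LSWZ} again excludes $X_{\rm sing}\cup\Supp B$.

Shokurov \cite[Conjecture~1]{Sho} conjectured that $d\ge a-1$ for a birational log Fano contraction, where $d$ is the least dimension of a component of the exceptional locus $N$ and $a=\mld(N)$. He reduced this to the existence of flips and an upper bound for minimal log discrepancies, which Landi \cite{Lan} has recently proved for algebraic varieties. Shokurov also wondered whether $a$ is related to the length $l$. Inequality \eqref{eq:IW} gives the relation $l+a\le d+1$. Equality holds for Francia's flip, where $(l,a,d)=(\frac12,\frac32,1)$. We have not found this inequality in the literature, even for projective varieties.

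Appendix~\ref{app} shows that the hypothesis on $Y$ and the constant in \eqref{eq:IW} are optimal. We do not classify the cases of equality.

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}

We work on a log resolution $M$. From \cite{LSWZ} we take the Green energy, the boundary-unitary frames, the exponential term in the functional and the use of a Blaschke factor.

\smallskip\noindent\textbf{Step 1. Conical metrics.} We compute second variations in smooth approximations of a conical metric whose cone angles tend to zero along the exceptional divisors. Log canonicity is what makes this possible.

\smallskip\noindent\textbf{Step 2. Bounded area at bounded cost.} The second variation gains exponentially in the area. Summing this gain over dyadic scales shows that discs of uniformly bounded area compute the disc envelope up to a bounded error.

\smallskip\noindent\textbf{Step 3. Moving centers.} We let the center of the disc move in a slice transverse to $F\cap N$. Only $\dim_x(F\cap N)$ of the $n$ variation fields then need to vanish at the origin.

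\smallskip\noindent\textbf{Step 4. The root of the bubble.} By Step 2 the limit disc is not contained in the divisors of positive log discrepancy over $N$. Its center lies over $N$, and its orders of contact there contribute $\mld(N)$.

\medskip\noindent\textbf{Conventions and organization.}
We put $dd^c=\frac i{2\pi}\partial\bar\partial$. We identify $\rho=\frac i{2\pi}\sum\rho_{a\bar b}\,dz^a\wedge d\bar z^b$ with the Hermitian form $(\rho_{a\bar b})$ and write $\rho(\xi)=\rho(\xi,\xi)$. The form $\Ric(\Omega)=-dd^c\log\det(\Omega_{a\bar b})$ represents $-K_M$. For prime divisors $E_i$ on $M$ we fix metrics on $\mathcal O(E_i)$, with curvature $\theta_i$ and canonical sections $|\sigma_i|\le1$. For $E=\sum e_iE_i$ we put $\theta_E=\sum e_i\theta_i$ and $\lambda_E=\sum e_i\log|\sigma_i|^2$, so that $\theta_E+dd^c\lambda_E=[E]$. Finally, $D_s=\{|z|<s\}$, and $\Av_s$ is the mean over $\{|z|=s\}$.

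Sections~\ref{sec:compact} and~\ref{sec:var} collect the tools. Sections~\ref{sec:min} and~\ref{sec:bubble} contain the variational argument. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and its consequences in Section~\ref{sec:cons}.

\section{Compactness of holomorphic discs and rational curves}\label{sec:compact}

Let $(M,\Omega)$ be a connected compact K\"ahler manifold of dimension $n$. A \emph{disc} is a holomorphic map $f:\D\to M$ of finite area $A(f)=\int_\D f^*\Omega$. It is \emph{closed} if it extends holomorphically past $\overline\D$. We put $f_s(z)=f(sz)$. For a smooth closed real $(1,1)$-form $\rho$ and $0<\ell\le\infty$, set
\[
w_\ell:=\min\{\log|z|^{-2},\ell\},\qquad W^\ell_\rho(f):=\int_\D w_\ell\,f^*\rho,\qquad Q_\rho:=W_\rho^\infty,\qquad W_\rho:=W^1_\rho .
\]
Throughout, $r:=e^{-1/2}$. With $s=e^{-\ell/2}$, a change of variables and Jensen's formula give
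\begin{equation}\label{eq:jensen}
W^\ell_\rho(f)=Q_\rho(f)-Q_\rho(f_s),\qquad \int_\D w_\ell\,dd^cu=\Av_1u-\Av_su .
\end{equation}
In particular $|Q_\rho(f)-Q_\rho(f_s)|\le C\ell A(f)$. If $f$ is closed and $\psi$ is $\rho$-psh near $f(\overline\D)$ and finite at $f(0)$, then
\begin{equation}\label{eq:submean}
Q_\rho(f)\ge\psi(f(0))-\Av_1\psi(f).
\end{equation}

\begin{theorem}[{\cite[Theorem~1.2]{LSWZ}; see also \cite{Mag11,Ros03}}]\label{thm:env}
The function $\varphi(y):=\inf\{Q_\rho(f):f(0)=y\}$ is $\rho$-psh or identically $-\infty$.
\end{theorem}

By \eqref{eq:submean}, $\varphi$ is the largest nonpositive $\rho$-psh function if $[\rho]$ is pseudoeffective. Otherwise $\varphi\equiv-\infty$.

We use $\eps$-regularity: a disc of sufficiently small area satisfies $|f'(0)|^2\le CA(f)$. We also use Gromov compactness, for rational curves and in the following form for discs \cite{Gro85,IS00}; see \cite[Lemma~2.2, Proposition~2.3 and Appendix~A]{LSWZ}.

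\begin{proposition}\label{prop:gromov}
A sequence of discs of bounded area has a subsequence $f_j$ with the following properties. There are a disc $f$, finitely many points $a\in\D$, and nonzero connected effective cycles $Z_a$ of rational curves through $f(a)$, such that $f_j\to f$ locally uniformly away from these points and
\[
f_j^*\rho\longrightarrow f^*\rho+\sum_a(\rho\cdot Z_a)\,\delta_a\quad\text{weakly on }\D
\]
for every smooth closed $\rho$. Put $Z:=Z_0$, and $Z:=0$ if the origin is not one of the points $a$. Then $f_j(0)$ converges to a point of $|Z|\cup\{f(0)\}$. For small $s$, every neighborhood of $|Z|\cup f(\overline D_s)$ contains $f_j(\overline D_s)$ for large $j$.
\end{proposition}

We call such a sequence \emph{convergent}, with \emph{bubble} $Z$ and \emph{root} $f(0)$. Since $w_\ell$ vanishes on $\partial\D$,
\begin{equation}\label{eq:asymp}
\lim_jW^\ell_\rho(f_j)=\ell\,\rho\cdot Z+O(1)\qquad(\ell\to\infty).
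\end{equation}
Effective cycles of bounded area have bounded periods, so they lie in finitely many real homology classes.

The \emph{Green energy} of a disc is
\[
\cE(f):=\int_{\D^2}\log\Big|\frac{1-z\bar w}{z-w}\Big|^2\,f^*\Omega(z)\,f^*\Omega(w)\in[0,\infty].
\]
Green functions increase with the domain, so $\cE(f_s)\le\cE(f)$. A bubble at $a$ would force $\cE(f_j)\to\infty$. Hence a sequence with bounded $A$ and $\cE$ has a locally uniformly convergent subsequence. Along it $Q_\rho$ and $W_\rho$ converge, and $A$ and $\cE$ are lower semicontinuous by Fatou's lemma.

\begin{lemma}\label{lem:curves}
Let $(X,\omega)$ be a compact K\"ahler space, and consider the rational curves $\Gamma\subset X$ with $\omega\cdot\Gamma$ below a fixed bound.
\begin{enumerate}
\item For each class $\alpha$, the numbers $\alpha\cdot\Gamma$ form a finite set.
\item If such curves $\Gamma_j$ pass through points tending to $x$, there is a rational curve $R$ through $x$ with $\alpha\cdot R\le\limsup\alpha\cdot\Gamma_j$ for every nef class $\alpha$.
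\end{enumerate}
\end{lemma}

\begin{proof}
Take a resolution $\mu$ by blow-ups and a small effective $\mathbb R$-divisor $E$ over $X_{\rm sing}$ such that $\mu^*\omega-E$ is a K\"ahler class. The strict transform of a curve $\Gamma\not\subset X_{\rm sing}$ has area at most $\omega\cdot\Gamma$. Repeat this with the components of $X_{\rm sing}$. In this way all our curves lift birationally, with bounded area, to finitely many compact K\"ahler manifolds. This gives (1).

For (2), a subsequence of the lifts converges to a connected cycle of rational curves in the same homology class. Its image in $X$ is connected, contains $x$ and is not a point. So one of its components maps onto a curve $R$ through $x$.
\end{proof}

\section{Families of holomorphic discs and their variations}\label{sec:var}

Write $\square:=\partial_\tau\partial_{\bar\tau}|_{\tau=0}$. In this section $\Omega$ is any K\"ahler form on $M$.

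\begin{proposition}\label{prop:tools}
Let $f$ be a disc of class $W^{1,3}$.
\begin{enumerate}
\item The bundle $f^*T_M$ has a holomorphic frame of class $W^{1,3}$ which is $\Omega$-orthonormal on $\partial\D$.
\item Let $\xi$ be a holomorphic section of $f^*T_M$ of class $W^{1,3}$, and let $c$ be a germ of holomorphic curve with $c(0)=f(0)$ and $c'(0)=\xi(0)$. There is a holomorphic family $f^\tau$, of class $C^2$ in $\tau$ with values in $W^{1,3}$, such that $f^0=f$, $\partial_\tau f^\tau|_{\tau=0}=\xi$ and $f^\tau(0)=c(\tau)$.
\item Along such a family $A$, $\cE$ and $W_\rho^\ell$ are finite and $C^2$. With $s=e^{-\ell/2}$,
\begin{gather}
\square W^\ell_\rho=\Av_1\rho(\xi)-\Av_s\rho(\xi),\qquad
\partial_\tau Q_\rho|_{\tau=0}=\frac1\pi\int_\D\frac{\rho(\xi,f')}z\,dx\,dy,\label{eq:var}\\
\square\cE\le2A(f)\max_{\partial\D}\Omega(\xi).\label{eq:green}
\end{gather}
\end{enumerate}
\end{proposition}

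\begin{proof}
Part (1) is \cite[Theorem~5.5]{LSWZ}, which follows \cite{BR}. The assertions on $\cE$ are \cite[Proposition~4.4]{LSWZ} in our normalization.

For (2), Forstneri\v c's theorem \cite{For07}, in the form of \cite[Lemma~5.2]{LSWZ}, gives fibre-preserving holomorphic coordinates near the graph of $f$ over $\overline\D$. In these coordinates $f$ and $\xi$ become maps $a,b:\D\to\mathbb C^n$ of class $W^{1,3}$, and we take
\[
f^\tau(z)=a(z)+\tau b(z)+c(\tau)-a(0)-\tau b(0).
\]

The densities $\rho((f^\tau)')$ are $C^2$ in $\tau$ with values in $L^{3/2}$, so we may differentiate under the integral. A local potential of $\rho$ shows that $\partial_\tau\rho((f^\tau)')|_{\tau=0}=\partial_z\rho(\xi,f')$ and $\square\rho((f^\tau)')=\partial_z\partial_{\bar z}\rho(\xi)$. The function $\rho(\xi)$ is continuous on $\overline\D$. Now \eqref{eq:jensen} and an integration by parts give \eqref{eq:var}.
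\end{proof}

The next lemma combines the Blaschke factor of \cite[Lemma~6.2]{LSWZ} with the mean inequalities of \cite[Section~9]{LSWZ}. It allows fields which do not vanish at the origin.

\begin{lemma}\label{lem:fields}
Let $f$ be of class $W^{1,3}$, let $T\subset T_{f(0)}M$ have codimension at most $k\le n$, and let $\mu$ be a linear form on $T_{f(0)}M$. There are holomorphic sections $\xi_1,\dots,\xi_n$ of class $W^{1,3}$, orthonormal on $\partial\D$, such that $\xi_i(0)\in T$ and $\partial_\tau Q_\rho|_{\tau=0}=\mu(\xi_i(0))$ in the direction $\xi_i$. Moreover,
\begin{equation}\label{eq:fields}
\Av_r\sum_i\Omega(\xi_i)\ge n\exp\frac{W_{\Ric(\Omega)}(f)-k-1}n,\qquad
\sum_i\square A\le k+1-\int_\D f^*\Ric(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Take a frame $e_i$ from Proposition~\ref{prop:tools}(1). After a constant unitary change, $e_i(0)\in T$ for $i>k$. Put $\xi_i=ze_i$ for $i\le k$ and $\xi_i=e_i$ for $i>k$.

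By \eqref{eq:var}, $\vartheta(\xi):=\partial_\tau Q_\rho|_{\tau=0}-\mu(\xi(0))$ is linear in $\xi$. After a second unitary change, $\vartheta(\xi_i)=0$ for $i\ge2$. Suppose $\vartheta(\xi_1)\neq0$, and let $B_b(z)=(z-b)/(1-\bar bz)$. By dominated convergence, $b\mapsto\vartheta(B_b\xi_1)$ extends continuously to $\overline\D$, with boundary values $-b\,\vartheta(\xi_1)$. It therefore vanishes at some $b\in\D$, and we replace $\xi_1$ by $B_b\xi_1$.

The logarithm of the Gram determinant of the $e_i$ vanishes on $\partial\D$, and its $dd^c$ is $-f^*\Ric(\Omega)$. Also $\Av_s\log|B_b|^2\ge-\ell$ for $s=e^{-\ell/2}$. Hence the Gram matrix $\Xi$ of the $\xi_i$ satisfies
\[
\Av_s\log\det\Xi\ge W^\ell_{\Ric(\Omega)}(f)-(k+1)\ell .
\]
The arithmetic--geometric mean inequality and the convexity of $\exp$ give $\Av_s\tr\Xi\ge n\exp(\frac1n\Av_s\log\det\Xi)$. For $\ell=1$ this is the first inequality. Since $e^u\ge1+u$, it also gives
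\[
\sum_i\square W^\ell_\Omega=n-\Av_s\tr\Xi\le(k+1)\ell-W^\ell_{\Ric(\Omega)}(f).
\]
Divide by $\ell$ and let $\ell\to0$. As $w_\ell/\ell\uparrow1$, we obtain the second inequality.
\end{proof}

\section{Minimizers for conical metrics}\label{sec:min}

In this section and the next we fix $(M,\Omega)$, an snc divisor $\Delta=\sum d_iE_i$ with $0<d_i<1$, and a smooth form
\[
\rho\in K_M+\Delta+[\Omega].
\]
Constants $C$ depend only on these data. Let $\varphi$ be the envelope of Theorem~\ref{thm:env}. The \emph{deficit} of a disc is
\[
\df(f):=Q_\rho(f)-\varphi(f(0))\in[0,\infty]
\]
if $[\rho]$ is pseudoeffective, and $\df(f):=0$ otherwise.

\subsection{Approximation of a conical metric}

The following construction is standard; compare \cite{CGP,JMR}.

\begin{lemma}\label{lem:cone}
There are K\"ahler forms $\Omega_\eta=\Omega+dd^cu_\eta$, $0<\eta\le1$, such that the $u_\eta$ are uniformly bounded, converge uniformly as $\eta\to0$, and
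\[
\Omega\le C\Omega_\eta,\qquad \Ric(\Omega_\eta)\ge\Omega-\rho-C\zeta_\eta\,\Omega,\qquad\zeta_\eta:=\sum_i\frac\eta{|\sigma_i|^2+\eta}.
\]
\end{lemma}

\begin{proof}
Write $\Ric(\Omega)=\Omega-\rho+\theta_\Delta+dd^cv$. By \cite{Yau78} we can solve
\[
\Omega_\eta^n=c_\eta e^v\prod_i(|\sigma_i|^2+\eta)^{-d_i}\,\Omega^n,\qquad\sup u_\eta=0 .
\]
The Ricci bound follows from
\[
\theta_i+dd^c\log(|\sigma_i|^2+\eta)\ge\frac\eta{|\sigma_i|^2+\eta}\,\theta_i .
\]
Since $d_i<1$, the densities converge in $L^p$ for some $p>1$. Ko\l odziej's uniform estimate and stability theorem \cite{Kol98,Kol03} give the assertions on $u_\eta$.

Put $\Theta=\tr_{\Omega_\eta}\Omega$. As $\Ric(\Omega_\eta)\ge-C\Omega$, the Chern--Lu inequality gives $\tr_{\Omega_\eta}dd^c\log\Theta\ge-C_1\Theta$. Also $\tr_{\Omega_\eta}dd^cu_\eta=n-\Theta$. The maximum principle for $\log\Theta-(C_1+1)u_\eta$ yields $\Theta\le C$.
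\end{proof}

By \eqref{eq:jensen}, the limit $W_*(f):=\lim_{\eta\to0}W_{\Omega_\eta}(f)$ exists uniformly in $f$, and
\begin{equation}\label{eq:Wstar}
C^{-1}W_\Omega\le W_*\le W_\Omega+C .
\end{equation}

\subsection{The variational inequality}

Let $S\subset M$ be compact. Let $\phi$ be $\rho$-psh near $S$, smooth near each point of $S$ where it is finite, and equal to $-\infty$ on $S\cap\Supp\Delta$. Let $\chi\ge0$ be smooth on $M$, with $dd^c\chi\le\lambda\Omega_\eta$ for all $\eta$, where $0\le\lambda\le\frac12$. For discs centered in $S$, set
\[
q(f):=\df(f)+\exp\big(Q_\rho(f)-\phi(f(0))\big),\qquad\cW(f):=W_*(f)+\Av_r\chi(f).
\]

\begin{proposition}\label{prop:ineq}
Let $\Lambda>0$ and $0<\eps\le1$, and assume that $m:=\inf(q+\Lambda\cW)$ is finite. Suppose that $S$ is a complex submanifold of codimension at most $k\le n$ near the center of every disc with $q+\Lambda\cW\le m+\eps$. Then one of these discs satisfies
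\begin{equation}\label{eq:ineq}
(1-\lambda)\exp\frac{W_{\Omega-\rho}(f)-k-1}n\le1+C\Big(\frac{m+2}\Lambda-\cW(f)\Big).
\end{equation}
If $\chi=0$, it also satisfies $W_\rho(f)\le0$.
\end{proposition}

\begin{proof}
Let $A_\eta$ and $\cE_\eta$ be the area and energy for $\Omega_\eta$. By radial approximation there is a closed disc $h$ with $q(h)+\Lambda\cW(h)\le m+\eps/4$.

We have $Q_{\Omega_\eta}\le Q_\Omega+C$ on all discs. Applied to a slight enlargement of $h$, this bounds $A_\eta(h)$. Applied to the compositions of $h$ with automorphisms of $\D$, it bounds the Green potential of $h^*\Omega_\eta$. So we can fix $0<a\le1$ with $a(A_\eta(h)+\cE_\eta(h))\le\eps/4$ for all $\eta$. Take $\eta$ so small that $\Lambda|W_*-W_{\Omega_\eta}|\le\eps/4$, and put
\[
J(f):=q(f)+\Lambda\big(W_{\Omega_\eta}(f)+\Av_r\chi(f)\big)+a\big(A_\eta(f)+\cE_\eta(f)\big).
\]

\smallskip\noindent\textbf{Step 1. Existence and regularity.}
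A minimizing sequence has bounded area and energy, and $\varphi$ and $\phi$ are upper semicontinuous. By Section~\ref{sec:compact}, $J$ has a minimizer $f$ centered in $S$. Comparison with $h$ gives
\begin{equation}\label{eq:near}
q(f)+\Lambda\cW(f)+a\big(A_\eta(f)+\cE_\eta(f)\big)\le m+\eps .
\end{equation}
In particular $aA_\eta(f)\le1$.

Passing from $f$ to $f_s$ does not increase $W_{\Omega_\eta}$ or $\cE_\eta$, and changes $q$ and $\Av_r\chi$ by $O(1-s)$. So the area of $f$ over $\D\setminus D_s$ is $O(1-s)$. By $\eps$-regularity, $|f'(z)|^2=O((1-|z|)^{-1})$. The integral of $|f'|^3$ over $\{2^{-i-1}<1-|z|\le2^{-i}\}$ is then $O(2^{-i/2})$, so $f\in W^{1,3}$.

If $\chi=0$, comparison with $f_r$ gives $q(f)\le q(f_r)$, that is, $W_\rho(f)\le0$.

\smallskip\noindent\textbf{Step 2. Second variation.}
By \eqref{eq:near}, $S$ is a submanifold near $y=f(0)$, and $\phi$ is smooth there. Apply Lemma~\ref{lem:fields} to $\Omega_\eta$, with $T=T_yS$ and $\mu=\partial\phi(y)$. Realize each $\xi_i$ by a family whose centers $c(\tau)$ lie in $S$.

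Along this family $Q_\rho-\phi\circ c$ has vanishing first derivative, and
\[
\square(Q_\rho-\phi\circ c)=\Av_1\rho(\xi_i)-(\rho+dd^c\phi)(\xi_i(0))\le\Av_1\rho(\xi_i).
\]
If $[\rho]$ is pseudoeffective, let $v$ be a potential of $\rho$ near $y$. Then $\df$ is the sum of the superharmonic function $-(\varphi+v)\circ c$ and the $C^2$ function $Q_\rho+v\circ c$, and $\square(Q_\rho+v\circ c)=\Av_1\rho(\xi_i)$. Since $J$ is minimal at $\tau=0$, averaging over small circles shows that its $C^2$ part has $\square\ge0$.

Now sum over $i$. On $\partial\D$ we have $\sum\rho(\xi_i)=\tr_{\Omega_\eta}\rho$, which is bounded by Lemma~\ref{lem:cone}. By \eqref{eq:green}, \eqref{eq:fields} and $\Ric(\Omega_\eta)\ge-C\Omega_\eta$, the last term of $J$ contributes at most $a(n+1+CA_\eta(f))\le C$. Therefore
\[
0\le C(1+q(f))+\Lambda\Big(n-(1-\lambda)\Av_r\sum_i\Omega_\eta(\xi_i)\Big).
\]
By \eqref{eq:fields} and \eqref{eq:near}, inequality \eqref{eq:ineq} holds with $W_{\Ric(\Omega_\eta)}$ in place of $W_{\Omega-\rho}$.

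\smallskip\noindent\textbf{Step 3. The limit $\eta\to0$.}
Denote the minimizer by $f^{(\eta)}$. By \eqref{eq:near} and $\Omega\le C\Omega_\eta$, its area and energy for $\Omega$ are bounded. A subsequence converges locally uniformly to a disc $f$. Along it $\cW$, $W_\rho$ and $W_\Omega$ converge, and $q(f)+\Lambda\cW(f)\le m+\eps$.

Thus $\phi(f(0))>-\infty$, so $f(0)\notin\Supp\Delta$ and $\zeta_\eta\circ f^{(\eta)}\to0$ almost everywhere. Dominated convergence on compact sets, together with the vanishing of $w_1$ on $\partial\D$, gives
\[
\int_\D w_1\,(f^{(\eta)})^*(\zeta_\eta\Omega)\longrightarrow0 .
\]
By Lemma~\ref{lem:cone}, $\liminf W_{\Ric(\Omega_\eta)}(f^{(\eta)})\ge W_{\Omega-\rho}(f)$. This proves \eqref{eq:ineq}.
\end{proof}

\section{Bubbles of least area}\label{sec:bubble}

Fix an open set $U\subset M$ and a $\rho$-psh function $\phi$ on $U$. Fix also a holomorphic function $g$ on $U$ with $|g|\le1$. We assume that $H:=\{g=0\}$ is nowhere dense and contains $U\cap\Supp\Delta$, and that $\phi$ is smooth on $U\setminus H$. Let $V\subset U$ be compact.

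\begin{definition}
A convergent sequence of closed discs $f_j$ is \emph{deep over $V$} if its centers lie in $V\setminus H$, its areas and deficits are bounded, and
\[
Q_\rho(f_j)-\phi(f_j(0))\longrightarrow-\infty .
\]
\end{definition}

For fixed $s$, the restrictions $(f_j)_s$ are again deep, with the same bubble and root. The bubble of a deep sequence satisfies
\begin{equation}\label{eq:leave}
Z\neq0\quad\text{and}\quad|Z|\not\subset U .
\end{equation}
Indeed, otherwise the sets $f_j(\overline D_s)$ lie in a fixed compact subset of $U$ for small $s$ and large $j$. Then \eqref{eq:submean} bounds $Q_\rho((f_j)_s)-\phi(f_j(0))$ from below.

\subsection{Existence of deep sequences}

\begin{proposition}\label{prop:exist}
Let $y_j\in V\setminus H$. Suppose that either $\varphi\equiv-\infty$, or $\varphi(y_j)$ is finite and $\varphi(y_j)-\phi(y_j)\to-\infty$. Then there is a deep sequence over $V$.
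\end{proposition}

\begin{proof}
Put $c_j=j$ in the first case and $c_j=\phi(y_j)-\varphi(y_j)$ in the second. Use $S=\{y_j\}$, the weight $\phi-c_j$ and $\chi=0$. Then $\inf q\le1$, so $m(\Lambda):=\inf(q+\Lambda W_*)$ satisfies $\lim_{\Lambda\to0}m(\Lambda)\le1$.

For $\Lambda\le1$, apply Proposition~\ref{prop:ineq} with $\eps=\Lambda$ and $k=n$. Using \eqref{eq:Wstar} and $W_\rho(f)\le0$, we get a disc with
\[
q(f)+\Lambda W_*(f)\le m(\Lambda)+\Lambda,\qquad W_*(f)\le C\big(1+m(\Lambda)+\log(1/\Lambda)\big).
\]
Taking $f$ as a competitor for $m(2\Lambda)$, we find
\[
1+m(2\Lambda)\le\big(1+m(\Lambda)\big)\big(1+C\Lambda(1+\log(1/\Lambda))\big).
\]
The product of the last factors over $\Lambda=2^{-i}$ converges. Hence $m(1)\le C$, independently of $j$.

Choose $f_j$ centered at $y_j$ with $q(f_j)+W_*(f_j)\le C$. Both $A((f_j)_r)$ and $|Q_\rho(f_j)-Q_\rho((f_j)_r)|$ are at most $CW_\Omega(f_j)$, which is bounded. Since $c_j\to\infty$, a subsequence of $(f_j)_r$ is deep.
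\end{proof}

\subsection{Minimal sequences}

Assume from now on that deep sequences over $V$ exist. Let $L=L(V)>0$ be the least area $\Omega\cdot Z$ of their bubbles. It is attained, because bounded area allows only finitely many classes. A deep sequence with $\Omega\cdot Z=L$ is called \emph{minimal}.

\begin{lemma}\label{lem:root}
Let $f_j$ be deep, with limit disc $f$ and bubble $Z$.
\begin{enumerate}
\item If the sequence is minimal, then $\rho\cdot Z\le0$.
\item Suppose that $[\rho]$ is pseudoeffective and that $\varphi-\sum\nu_i\log|\sigma_i|^2$ is bounded above, for some prime divisors $E_i$ and numbers $\nu_i>0$. Then the orders $o_i:=\operatorname{ord}_0f^*E_i$ are finite, and $\rho\cdot Z\le-\sum\nu_io_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $\rho\cdot Z>0$, and let $\eps>0$ be small. After restricting the discs, we may assume for large $j$ that
\[
|A(f_j)-L|<\eps,\qquad\Big|\int_\D f_j^*\rho-\rho\cdot Z\Big|<\eps .
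\]
Choose $s_j$ with $A((f_j)_{s_j})=L-\eps$. For $s\ge s_j$ we have $\int_{D_s}f_j^*\rho\ge\rho\cdot Z-C\eps>0$. This integral is the derivative of $Q_\rho((f_j)_s)$ with respect to $\log s^2$. Hence $Q_\rho((f_j)_{s_j})\le Q_\rho(f_j)$. A subsequence of $(f_j)_{s_j}$ is then deep, with a bubble of area less than $L$, which is impossible.

(2) Let $s=e^{-\ell/2}$ be small. By \eqref{eq:jensen}, and \eqref{eq:submean} applied to $(f_j)_s$,
\[
W^\ell_\rho(f_j)\le\df(f_j)+\Av_s\varphi(f_j).
\]
On $\{|z|=s\}$ the maps $f_j$ converge uniformly to $f$. By \eqref{eq:asymp} and Fatou's lemma,
\[
\ell\,\rho\cdot Z\le\sum\nu_i\Av_s\log|\sigma_i(f)|^2+O(1).
\]
So $f(\D)\not\subset E_i$, and the right side is $-\ell\sum\nu_io_i+O(1)$. Let $\ell\to\infty$.
\end{proof}

\begin{proposition}\label{prop:index}
Let $h_j$ be a minimal sequence over $V$, with root $p$. Let $\Sigma$ and $S_j\ni h_j(0)$ be compact subsets of $V$ such that $S_j$ is a complex submanifold of codimension at most $k\le n$ at each of its points outside $\Sigma\cup H$. Suppose that $p$ is not in the closure of the set of roots of minimal sequences centered in $\Sigma$. Then some minimal sequence over $V$ has
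\[
(\Omega-\rho)\cdot Z\le k+1 .
\]
In particular, $L(V)\le n+1$.
\end{proposition}

\begin{proof}
Fix a small $\lambda>0$ and a function $\chi$ as in Section~\ref{sec:min} which vanishes only at $p$. Then fix a small $\eps>0$. Restricting the $h_j$ to a small disc, we may assume $\cW(h_j)\le L+\eps/2$ for large $j$. Here we use that $W_*$ is a uniform limit of the $W_{\Omega_\eta}$, and that $\Omega_\eta\cdot Z=\Omega\cdot Z$. Put
\[
\phi_j:=\phi+\delta_j\log|g|^2-c_j,\qquad c_j:=\phi(h_j(0))-Q_\rho(h_j)\to\infty,
\]
where $\delta_j>0$ satisfies $\delta_j\log|g(h_j(0))|^2\ge-1$. Let $q_j$ be the functional defined by $S_j$ and $\phi_j$. The numbers $q_j(h_j)$ are bounded, so we can fix $\Lambda$ with $q_j(h_j)+2\le\Lambda\eps/2$. Then $m_j:=\inf(q_j+\Lambda\cW)$ satisfies
\begin{equation}\label{eq:mj}
m_j+2\le\Lambda(L+\eps).
\end{equation}

\smallskip\noindent\textbf{Step 1. Almost minimizing discs.}
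For infinitely many $j$, let $f_j$ be any disc centered in $S_j$ with $q_j(f_j)+\Lambda\cW(f_j)\le m_j+1$. Then $q_j(f_j)$ is bounded and $\cW(f_j)\le L+\eps$. Put $r'=e^{-1/4}>r$. Since $\phi_j\le\phi-c_j$, a subsequence of $(f_j)_{r'}$ is deep over $V$. Its bubble has $\Omega\cdot Z\ge L$.

Choose $\eta$ with $|W_*-W_{\Omega_\eta}|\le\eps$. The positive measures $w_1f_j^*\Omega_\eta$ have mass at most $L+2\eps-\Av_r\chi(f_j)$, and in the limit they put mass $\Omega\cdot Z$ at the origin. Hence $\Omega\cdot Z\le L+2\eps$ and, for every $s>0$,
\begin{equation}\label{eq:rest}
\liminf\cW(f_j)\ge L-\eps,\qquad\limsup\Av_r\chi(f_j)\le2\eps,\qquad\limsup\int_{|z|>s}w_1f_j^*\Omega\le C\eps .
\end{equation}
For small $\eps$, the finiteness of classes forces $\Omega\cdot Z=L$, so the sequence is minimal. By \eqref{eq:rest} there are no other bubbles in $D_{r'}$, and the limit of the $f_j$ has area at most $C\eps$ there. By $\eps$-regularity, the image of $\overline D_r$ has diameter at most $C\sqrt\eps$. So the root $p'$ satisfies $\chi(p')\le2\eps+C\sqrt\eps\sup|d\chi|$, and it is as close to $p$ as we wish when $\eps$ is small.

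\smallskip\noindent\textbf{Step 2. The bound.}
By Step 1 and the hypothesis on $p$, for large $j$ no disc with $q_j+\Lambda\cW\le m_j+1$ is centered in $\Sigma$. None is centered in $H$, where $\phi_j=-\infty$. So Proposition~\ref{prop:ineq} applies, and Step 1 applies to the discs $f_j$ which it provides. By \eqref{eq:ineq}, \eqref{eq:mj} and \eqref{eq:rest},
\[
(\Omega-\rho)\cdot Z\le\limsup W_{\Omega-\rho}(f_j)+C\eps\le k+1+C(\lambda+\eps).
\]
Cycles of area $L$ lie in finitely many classes. Thus $(\Omega-\rho)\cdot Z\le k+1$ if $\lambda$ and $\eps$ were small enough.

For the last assertion, take $S_j=\{h_j(0)\}$ and $\Sigma=\emptyset$, and use Lemma~\ref{lem:root}(1).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

All resolutions are composites of blow-ups. We recall three facts from \cite[Section~3]{Bou04}. Minimal multiplicities are lower semicontinuous on the pseudoeffective cone. They do not increase when a nef class is added. For a big class they are the Lelong numbers of a current with minimal singularities.

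\begin{lemma}\label{lem:nu}
Let $\pi:M\to X$ be a resolution and $\gamma$ a class on $X$.
\begin{enumerate}
\item If $\gamma$ is pseudoeffective and $\kappa$ is K\"ahler on $M$, then $\pi^*\gamma+\kappa$ contains a positive current with analytic singularities, all lying over $\NNef(\gamma)$.
\item If $\gamma$ is pseudoeffective and $s>0$, then $\NNef(\gamma+s\omega)$ is contained in a proper analytic set whose divisorial components $E$ have $\nu(\gamma,E)>0$.
\item If $\gamma$ is not pseudoeffective and $P\ge0$ is exceptional, then $\pi^*\gamma+P$ is not pseudoeffective.
\item If $\gamma$ is big, and each component $E$ of $P\ge0$ is exceptional or has $\nu(\gamma,E)>0$, then $\nu(\pi^*\gamma+P,E)\ge\nu(\gamma,E)+\operatorname{mult}_EP$ for every prime divisor $E\subset M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Demailly's regularization \cite{Dem92} to a current with minimal singularities in $\pi^*\gamma+\kappa/2$. The singularities of the result lie at points where $\pi^*\gamma$ has positive minimal multiplicity. Blowing up such a point shows that it lies over $\NNef(\gamma)$.

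For (2), write $s\pi^*[\omega]=[\kappa]+E'$ with $\kappa$ K\"ahler and $E'\ge0$ exceptional. Take the image of $\Supp E'$ and of the singular set in (1).

On a normal space, psh functions extend across analytic sets of codimension two \cite{GR56}. So if $P$ is exceptional, each positive current in $\pi^*\gamma+P$ is the sum of $[P]$ and a positive current in $\pi^*\gamma$. This gives (3).

For (4), write $P=P_1+P_2$, where $P_2$ is the exceptional part. Let $T_0\in\pi^*\gamma$ have minimal singularities, and choose $b>0$ with $bT_0\ge[P_1]$. If $T\in\pi^*\gamma+P$ is positive, then $T+bT_0-[P_1]$ is the sum of $[P_2]$ and a positive current in $(b+1)\pi^*\gamma$. Compare Lelong numbers along $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma_s:=\gamma_0+s\omega$, where $\gamma_0$ is a smooth representative of $K_X+B$. In case (1) put $N:=X$. By Lemma~\ref{lem:curves}(1) there is $c_0>0$ such that $\omega\cdot\Gamma\ge c_0$ for all rational curves $\Gamma\subset X$.

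\smallskip\noindent\textbf{Step 1. Choice of a resolution.}
Choose $t<t_1<t_2$ close to $t$. If $\gamma_t$ is not pseudoeffective, we may assume that $\gamma_{t_2}$ is not either. Otherwise we may assume that $\nu(\gamma_{t_2},G)>0$ for a divisor $G$ whose center contains $x$. After blowing up a point of $G$ over $x$, its center is exactly $x$.

In case (2), we may also assume that each divisor $E\subset N$ with $\nu(\gamma_t,E)>0$ has $\nu(\gamma_{t_2},E)>0$. Intersect $N$ with the set given by Lemma~\ref{lem:nu}(2) for $\gamma_t$ and $s=t_1-t$. This can only improve the asserted bound. We now have $N\supset\NNef(\gamma_{t_1})$, and $\nu(\gamma_{t_2},E)>0$ for every divisor $E\subset N$.

Take a log resolution $\pi:M\to X$ and an snc divisor $D=\sum E_i$ containing the exceptional locus, the strict transform of $B$, and $G$ if it is defined. In case (2) we require $\pi^{-1}(N)$ to be a union of components of $D$. Write
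\[
K_M+\sum b_iE_i=\pi^*(K_X+B),\qquad a_i:=1-b_i .
\]
Let $I$ index the components which are exceptional or, in case (2), lie over $N$. Put
\[
D':=\sum_{i\in I}E_i+\sum_{i\notin I}\min\{b_i,1\}E_i,\qquad
P:=\sum_{i\in I}\max\{a_i,0\}E_i,\qquad P^-:=\sum_i\max\{-a_i,0\}E_i,
\]
and write $P=\sum p_iE_i$. Then $K_M+D'=\pi^*(K_X+B)+P-P^-$. The divisor $P^-$ misses $\pi^{-1}(x)$, and it is zero in case (2).

Fix a K\"ahler form $\kappa$ with $\kappa-\theta_{D'}>0$. For small $\eps>0$ we apply the preceding sections to
\[
\Delta:=(1-\eps)D',\qquad\Omega:=t_2\pi^*\omega+\eps\kappa,\qquad
\rho:=\pi^*\gamma_{t_2}+\theta_P-\theta_{P^-}+\eps(\kappa-\theta_{D'}).
\]
If $\gamma_t$ is not pseudoeffective, then neither is $[\rho]$ for small $\eps$, by Lemma~\ref{lem:nu}(3).

If $[\rho]$ is pseudoeffective, let $\nu_i$ be the generic Lelong number of $\varphi$ along $E_i$. Then $\varphi-\sum\nu_i\log|\sigma_i|^2$ is bounded above. For $E_i\not\subset\Supp P^-$ we have $\nu_i\ge\nu([\rho]+P^-,E_i)$. Given $\delta>0$, Lemma~\ref{lem:nu}(4) and lower semicontinuity allow us to fix $\eps$ so that
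\begin{equation}\label{eq:nu}
\nu_i\ge p_i-\delta\quad\text{for all }i,\qquad\nu_G>p_G .
\end{equation}
The number $\delta$ is specified in Step 4, independently of $\eps$.

In case (2), Lemma~\ref{lem:nu}(1) gives a $\big(\pi^*\gamma_{t_1}+\eps(\kappa-\theta_{D'})\big)$-psh function $\psi\le0$ which is locally bounded outside $\pi^{-1}(N)$. Thus
\begin{equation}\label{eq:psi}
\rho+dd^c(\psi+\lambda_P)\ge(t_2-t_1)\pi^*\omega,\qquad\varphi\ge\psi+\lambda_P .
\end{equation}

\smallskip\noindent\textbf{Step 2. Deep sequences near $x$.}
Put $k:=\dim_x(F\cap N)$. Embed a small neighborhood $X_0$ of $x$ in an affine space, with coordinates $z$ centered at $x$. We may assume that $X_0$ misses $\pi(\Supp P^-)$, and that $\gamma_{t_2}=dd^cv$ on $X_0$ with $v$ smooth and bounded. Choose a generic orthogonal projection $z'$ to $\mathbb C^k$. Then $x$ is isolated in $F\cap N\cap\{z'=0\}$, and $z'|_{X_0}$ has generic rank $k$.

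After shrinking $X_0$, choose a nonzero holomorphic function of modulus at most $1$ which vanishes on $\pi(D)$ and at the critical points of $z'$. Let $g$ be its pull-back to $U:=\pi^{-1}(X_0)$, and put
\[
\phi:=\lambda_P-\lambda_{P^-}-v\circ\pi,\qquad V_u:=\pi^{-1}\{|z|\le u\}.
\]
On $U$ we have $\rho+dd^c\phi=[P]+\eps(\kappa-\theta_{D'})\ge0$.

If $[\rho]$ is pseudoeffective, then $\varphi-\phi$ tends to $-\infty$ at a general point of $G$, by \eqref{eq:nu}. So in all cases Proposition~\ref{prop:exist} gives deep sequences over every $V_u$. By Proposition~\ref{prop:index}, $L(V_u)\le n+1$. This number is monotone in $u$ and takes finitely many values, so it is constant for small $u$.

The centers of a deep sequence converge to a point of $\pi^{-1}(N)$. This is trivial in case (1). In case (2), \eqref{eq:psi} gives $Q_\rho(f_j)-\phi(f_j(0))\ge\psi(f_j(0))-O(1)$, so $\psi(f_j(0))\to-\infty$.

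\smallskip\noindent\textbf{Step 3. Slices.}
For $y,y'\in M$, write $y\sim y'$ if both lie on a connected cycle of rational curves of area at most $n+1$. By Gromov compactness this relation is closed.

Fix $u$ in the range where $L(V_u)$ is constant, and so small that $F\cap N$ misses $\{z'=0,\ |z|=u\}$. For $0<u'<u$ put $\Sigma:=\pi^{-1}\{|z|=u,\ |z'|\le u'\}$. If $u'$ is small, there is no triple
\begin{equation}\label{eq:triple}
y\sim p\sim y',\qquad y\in\Sigma\cap\pi^{-1}(N),\quad y'\in V_{u'} .
\end{equation}
Otherwise, letting $u'\to0$, we would find a point of $N\cap\{z'=0,\ |z|=u\}$ joined to $x$ by rational curves $\Gamma$ with $t\,\omega\cdot\Gamma\le n+1$. That point would lie in $F$.

Let $h_j$ be minimal over $V_{u'}$, hence over $V_u$, with root $p$. Then $p\sim\lim h_j(0)\in V_{u'}$. If $p$ were a limit of roots of minimal sequences centered in $\Sigma$, Step 2 would give a triple \eqref{eq:triple}. So Proposition~\ref{prop:index} applies to
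\[
S_j:=\{y\in V_u:\ z'(\pi(y))=z'(\pi(h_j(0)))\}.
\]
It gives a minimal sequence $f_j$ over $V_u$, with limit disc $f$ and bubble $Z$, such that
\begin{equation}\label{eq:key}
t_2\,\pi^*\omega\cdot Z-\rho\cdot Z\le(\Omega-\rho)\cdot Z\le k+1 .
\end{equation}
The connected set $|Z|$ meets $V_u$ and, by \eqref{eq:leave}, leaves $U$. Hence a component of $Z$ maps onto a rational curve $R_u$ meeting $\{|z|\le u\}$, and $c_0\le\omega\cdot R_u\le\pi^*\omega\cdot Z$.

By Lemma~\ref{lem:root}(1), $t\,\omega\cdot R_u\le k+1$. Letting $u\to0$ and using Lemma~\ref{lem:curves}(2), we obtain (1). We also obtain (2) when $\mld(N)=0$.

\smallskip\noindent\textbf{Step 4. The root lies over $N$.}
Assume that we are in case (2) and $\mld(N)>0$. Then $P\ne0$. Let $p_0$ be its least positive coefficient. We take $\delta$ so small that
\[
\delta<p_0/2,\qquad2(n+1)\delta/p_0<(t_2-t_1)c_0,\qquad\delta<(t_2-t)c_0 .
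\]
In the sums below, $i$ runs over the components of $P$. For these, $\nu_i\ge p_0/2$. Lemma~\ref{lem:root}(2) and \eqref{eq:key} give
\begin{equation}\label{eq:gain}
\rho\cdot Z\le-\sum\nu_io_i,\qquad t_2\,\pi^*\omega\cdot Z+\sum\nu_io_i\le k+1 .
\end{equation}
In particular $\sum o_i\le2(n+1)/p_0$.

Suppose that $\pi(f(0))\notin N$. By \eqref{eq:jensen}, \eqref{eq:psi} and $\psi+\lambda_P\le0$,
\[
W^\ell_\rho(f_j)\ge(t_2-t_1)W^\ell_{\pi^*\omega}(f_j)+\Av_s(\psi+\lambda_P)(f_j),\qquad s=e^{-\ell/2}.
\]
The function $\psi$ is bounded near $f(0)$, and $f(\partial D_s)$ misses $\Supp P$ for small $s$. As $j\to\infty$, the last term is therefore $-\ell\sum p_io_i+O(1)$. By \eqref{eq:asymp}, \eqref{eq:gain} and \eqref{eq:nu},
\[
(t_2-t_1)c_0\le\rho\cdot Z+\sum p_io_i\le\delta\sum o_i\le2(n+1)\delta/p_0 .
\]
This contradicts the choice of $\delta$.

Thus $f(0)$ lies on a component $E_i$ of $\pi^{-1}(N)$. For it, $o_i\ge1$ and $\nu_i\ge a_i-\delta\ge\mld(N)-\delta$. By \eqref{eq:gain},
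\[
t\,\omega\cdot R_u\le t_2\,\omega\cdot R_u-(t_2-t)c_0\le k+1-\mld(N).
\]
Letting $u\to0$ completes the proof.
\end{proof}

\section{Non-nef subvarieties and lengths}\label{sec:cons}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Put $\rho=t\omega-\Ric(\omega)$. The hypothesis of \cite[Theorem~1.1]{LSWZ} at $x$ implies $\varphi(x)=-\infty$. Outside $N$ some $\rho$-psh function is finite, so $x\in N$.

Let $t'<t$. If $x\notin\NNef(K_X+t'\omega)$, Lemma~\ref{lem:nu}(1) gives a K\"ahler current in $K_X+t\omega$ with analytic singularities missing $x$. Hence $N\subset\NNef(K_X+t'\omega)$. If $N\ne X$, a K\"ahler current in $K_X+t\omega$ with analytic singularities exactly along $N$ \cite[Theorem~3.17]{Bou04} gives the reverse inclusion for $t'$ close to $t$. Apply Theorem~\ref{thm:main} with $F=X$ and $\mld(N)=n-\dim N$. Then let $t'\uparrow t$, using Lemma~\ref{lem:curves}(1).
\end{proof}

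\begin{lemma}\label{lem:Y}
If $L_Y(\gamma)<0$, then $Y\subset\NNef(\gamma)$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is pseudoeffective, and then $Y\ne X$. Take a resolution $\pi$ with a K\"ahler form $\kappa$ and a smooth prime divisor $G$ mapping onto $Y$. If $\nu(\gamma,G)=0$, then $\pi^*\gamma|_G$ is pseudoeffective \cite{Bou04}. But
\[
\int_G\pi^*(\gamma\wedge\omega_1\wedge\dots\wedge\omega_{d-1})\wedge\kappa^{n-1-d}
\]
is a positive multiple of $L_Y(\gamma)$, hence negative. So $\nu(\gamma,G)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MM}]
Put $b:=-L_Y(K_X+B)$. Every K\"ahler class $\omega$ has $L_Y(\omega)>0$, since $K_X+B+s\omega$ is K\"ahler for large $s$.

First let $\alpha$ be K\"ahler and $0<t<b/L_Y(\alpha)$. By Lemma~\ref{lem:Y},
\[
Y\subset\NNef(K_X+B+t\alpha)\subset\NNef(K_X+B).
\]
Theorem~\ref{thm:main} with $F=X$ gives a rational curve with $t\,\alpha\cdot R\le c$ through every log canonical point of $Y$. For the constant $c=n$, take $N$ from Lemma~\ref{lem:nu}(2). These points are dense in $Y$. By Lemma~\ref{lem:curves} we reach every $x\in Y$, and we may let $t\uparrow b/L_Y(\alpha)$.

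For nef $\alpha$ we argue as in \cite[Section~8]{LSWZ}. For $\eps>0$ there is a rational curve $R_\eps$ through $x$ with
\[
(\alpha+\eps\omega)\cdot R_\eps\le cL_Y(\alpha+\eps\omega)/b .
\]
Suppose that $\alpha\cdot R_\eps>cL_Y(\alpha)/b$ for all $\eps$. Then $\omega\cdot R_\eps<cL_Y(\omega)/b$. So the numbers $\alpha\cdot R_\eps$ form a finite set, and yet they tend to $cL_Y(\alpha)/b$ from above. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
Choose an irreducible $Y\ni x$ of dimension $d\ge1$ with $\int_Y\alpha^d=0$. Let $i<d$ be maximal with $\int_Y\alpha^i\wedge\omega^{d-i}>0$, and put $L_Y(\gamma)=\int_Y\gamma\wedge\alpha^i\wedge\omega^{d-i-1}$. Then $L_Y(\alpha)=0<L_Y(\omega)$.

By Lemma~\ref{lem:curves}(1) we can fix $j$ so large that, for the K\"ahler class $\omega':=\omega+j\alpha$, every rational curve with $\omega'\cdot\Gamma\le2n+2$ is $\alpha$-trivial. For $\frac12<t<1$ the class
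\[
\gamma:=K_X+B+t\omega'=(1+tj)\alpha-(1-t)\omega
\]
has $L_Y(\gamma)<0$. Thus $x\in\NNef(\gamma)$, and $F$ satisfies the hypothesis of Theorem~\ref{thm:main} for $t\omega'$.

If $N\ne X$, then $\alpha$ is big. In this case $N$ is analytic, and $\alpha$ contains a K\"ahler current whose potentials are locally bounded outside $N$. This is the theorem of Collins--Tosatti \cite{CT15}, extended to normal spaces by Hacon--P\u aun \cite{HP24}. Hence $\NNef(\gamma)\subset N$ for $t$ close to $1$.

In either case Theorem~\ref{thm:main} gives a rational curve $R$ through $x$ with $t\,\omega'\cdot R\le\dim_xF+1-\mld(N)$. It is $\alpha$-trivial, so $\omega'\cdot R=\omega\cdot R=-(K_X+B)\cdot R$. Let $t\uparrow1$ and use Lemma~\ref{lem:curves}(1).

For a contraction, take for $\alpha$ a large multiple of the pull-back of a K\"ahler class.
\end{proof}

\appendix
\section{Optimality of the hypothesis and of the constant}\label{app}

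\noindent\textbf{The hypothesis.}
Let $\Gamma$ be a non-hyperelliptic curve of genus $g\ge3$ with an involution $\iota$ whose quotient is elliptic. The surface $X=\operatorname{Sym}^2\Gamma$ embeds in the Jacobian of $\Gamma$, so it has no rational curves. The curve $Y=\{p+\iota(p):p\in\Gamma\}$ is elliptic. Its pull-back to $\Gamma\times\Gamma$ is the graph of $\iota$, so $Y^2=1-g$. For every $b>1$,
\[
(K_X+bY)\cdot Y=(b-1)(1-g)<0 .
\]
Thus Theorem~\ref{thm:MM} can fail as soon as the log discrepancy along $Y$ is negative.

\medskip
\noindent\textbf{The constant.}
Let $k,m\ge1$. Let $X'$ be the projective completion of $\mathcal O(-1)^{\oplus m}$ over $\PP^k$, and put $X=X'\times T$ for a complex torus $T$. The zero section of $X'$ can be contracted to a point. The induced contraction of $X$ has exceptional locus $N=\PP^k\times T$ and nontrivial fibres $F=\PP^k$.

Let $H_1,\dots,H_m\supset N$ be the divisors defined by the fibre coordinates, and let $B=\sum b_iH_i$ with $0\le b_i\le1$. Then $\mld(N)=a:=\sum(1-b_i)$. A line $R\subset F$ has $H_i\cdot R=-1$, so
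\[
-(K_X+B)\cdot R=k+1-m+\sum b_i=\dim F+1-a .
\]
When $a<k+1$, the divisor $-(K_X+B)$ is relatively ample, and no contracted curve has smaller degree. Equality therefore holds in \eqref{eq:IW} for all $k,m\ge1$, all $n\ge k+m$, and all real $a\in[0,m]$ with $a<k+1$. Consequently the constant in Theorem~\ref{thm:main}(2) cannot be lowered for any of these values.

\end{document}
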